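\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\MM}{M}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title{Odd degree extensions in the rational\\construction of Lie algebras of type $E_7$}
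\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Petrov's $D_6+A_1$-construction gives every Lie algebra of type $E_7$ after some extension of odd degree. We show that this degree can be taken to be a power of $3$, and that a cubic extension suffices when the Tits algebra has index at most $2$. If the Tits algebra is split, the extension can be dropped exactly when the Lie algebra splits over an extension of degree prime to $3$. This criterion fails in index $2$. The counterexample comes from a division algebra of degree $8$ with no quadratic subfield.
\end{abstract}

\section{Introduction}

In \cite{Pe} Victor Petrov built Lie algebras of type $E_7$ from algebras of degree $12$ with orthogonal involution, and proved that this $D_6+A_1$-construction is exhaustive up to extensions of odd degree. The extension in his proof comes from the index $63$ of $W(D_6+A_1)$ in $W(E_7)$, and nothing more is said about it. It cannot always be omitted, because every algebra produced by the construction splits over an extension of $2$-power degree. So one asks which extensions are really needed, and whether this obstruction at the prime $3$ is the only one.

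Our answers depend on the index $n\in\{1,2,4,8\}$ of the Tits algebra. We prove that an extension of degree dividing $3$ suffices for $n\le 2$, and one of degree dividing $3^{n-1}$ for $n=4,8$ (Theorem~\ref{thmDeg}). For $n=1$ the obstruction at $3$, which is detected by the Rost invariant, is the only one, both for the $D_6+A_1$-construction and for the $7A_1$-construction of \cite{Pe} (Theorem~\ref{thmCrit}). For $n=2$ it is not the only one: there is a Lie algebra that splits over an extension of degree $8$ and still needs the cubic extension (Theorem~\ref{thmEx}). Thus the bound is optimal for $n\le 2$. We do not know the optimal bound for $n=4,8$, and for $n=8$ we improve only the prime factorization of the degree, not its size.

Let us place this among earlier results. Garibaldi \cite{Ga01} reduced torsors under the simply connected group $E_7^{sc}$ to $E_6\rtimes\mu_4$. L\"otscher and MacDonald \cite{LM17} reduced them to a subgroup with identity component of type $D_4+3A_1$; the bound $3$ for $n=1$ follows at once from their work, and we claim no novelty for it. For the adjoint group the reductions known to us, including the recent ones in \cite{GOY}, allow an arbitrary extension of odd degree. Petrov and Semenov \cite{PS}, following Atsuyama, studied the relative position of two points of the symmetric space $E_7/(D_6+A_1)$. The three subgroups of type $A_1$ that we attach to a general pair of points belong to that geometry. Finally, Rowen \cite{Ro78} showed that division algebras of degree $8$ and exponent $2$ contain triquadratic subfields. To our knowledge it has been open whether every division algebra of degree $8$ contains a quadratic subfield (cf. \cite{KMR}); Theorem~\ref{thmDiv} shows that it does not.

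The positive results are obtained by multiplying an involution defined over a quadratic extension by its Galois conjugate. This trades a quadratic extension for a cubic one, and the trade can be repeated. For the negative result we expand a hypothetical square-central element in a basis of $\MM_8$ graded by a finite abelian group. Using such gradings against generic algebras is an idea of Amitsur \cite{Am72}, put in geometric form by Reichstein and Youssin \cite{RY00}. Their arguments look at one leading term; ours compares the leading terms at the two ends of an edge of the Newton polytope.

\section{Involutions and quadratic extensions}\label{secInv}

Throughout, $F$ is a field of characteristic not $2$ with separable closure $F_s$. Over a finite field all groups of type $E_7$ are split, so we assume that $F$ is infinite. Let $\g$ be a Lie algebra of type $E_7$ over $F$, let $G=\Aut(\g)$ be its adjoint group, and let $\xi\in\HH^1(F,E_7^{ad})$ be its class. The \emph{Tits algebra} of $\g$ is the twist by $\xi$ of the endomorphism algebra of the $56$-dimensional representation. Its exponent divides $2$, so its index divides $8$.

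Denote by $H=(\HSpin_{12}\times\SL_2)/\mu_2$ the subgroup of type $D_6+A_1$ in $E_7^{ad}$. We say that $\g$ \emph{arises from the $D_6+A_1$-construction} if $\xi$ lies in the image of $\HH^1(F,H)$. These are the algebras constructed in \cite[\S~3]{Pe}.

In the notation of \cite{Bou}, the highest root is $\gamma=\varpi_1=\eps_8-\eps_7$, and $\varpi_7=\eps_6+\frac12\gamma$. The roots are $\pm\gamma$, the vectors $\pm\eps_i\pm\eps_j$ with $i<j\le6$, and $64$ vectors of the form $\frac12(\pm\gamma\pm\eps_1\pm\dots\pm\eps_6)$. We identify roots with coroots, so that weights are cocharacters of a maximal torus of the adjoint group. An involution in $G$ is \emph{of type $D_6+A_1$} if it is geometrically conjugate to $\gamma(-1)$, and \emph{of type $E_6$} if it is geometrically conjugate to $\varpi_7(-1)$. The involutions of type $D_6+A_1$ form an $F$-variety $Y$.

Let $K$ be a quadratic \'etale $F$-algebra and $X$ a $G$-homogeneous variety. A point of $X(K)$ gives a pair $(z,z')\in X(F_s)^2$, and every element of $\Gal(F_s/F)$ fixes $z$ and $z'$ or interchanges them. The rational points of the reductive group $R_{K/F}(G_K)$ are Zariski dense \cite[18.3]{Bor}. Hence
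\begin{equation}\label{eqDense}
\text{if $X(K)\ne\varnothing$, then these pairs are dense in $X\times X$.}
\end{equation}

\begin{lem}\label{lemY}
\begin{enumerate}
\item The algebra $\g$ arises from the $D_6+A_1$-construction if and only if $Y(F)\ne\varnothing$.
\item If $G$ has a parabolic subgroup of type $P_1$ over a quadratic \'etale algebra, then $Y(F)\ne\varnothing$.
\item If $Y(F)\ne\varnothing$, then $\g$ splits over an extension of $2$-power degree.
\end{enumerate}
\end{lem}
\begin{proof}
1. The centralizer of $\gamma(-1)$ is smooth with identity component $H$. It is connected, since the stabilizer of $\{\pm\gamma\}$ in the Weyl group is $W(D_6+A_1)$. So $Y$ is the twist of $E_7^{ad}/H$ by $\xi$, and the claim is \cite[I, Prop.~37]{Se}.

2. By \eqref{eqDense} we may assume that the two parabolic subgroups $P$, $P'$ are opposite. Their common Levi subgroup $P\cap P'$ is defined over $F$. Its center is a one-dimensional torus, geometrically conjugate to the image of $\gamma$. The unique involution of this torus lies in $Y(F)$.

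3. The centralizer of a point of $Y(F)$ has rank $7$ and inner type $D_6+A_1$. It is described by a quaternion algebra and an algebra of degree $12$ with orthogonal involution. An extension of $2$-power degree splits both algebras, and a tower of quadratic extensions then makes the involution hyperbolic. Over the resulting field $G$ contains a split torus of rank $7$.
\end{proof}

The next proposition is our main tool. Its geometric half is a case of the Cartan decomposition for symmetric varieties (see \cite{Ri82}), which we check directly.

\begin{prop}\label{propTrade}
Let $K$ be a quadratic \'etale $F$-algebra. If $G(K)$ contains an involution of type $D_6+A_1$ or of type $E_6$, then $Y(L)\ne\varnothing$ for some cubic \'etale $F$-algebra $L$.
\end{prop}
\begin{proof}
We first work over an algebraic closure, with a fixed maximal torus. Consider the two sets of pairwise orthogonal roots
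$$
\Sigma_1=\{\eps_1\pm\eps_2,\ \eps_3\pm\eps_4\},\qquad
\Sigma_2=\{\eps_6\pm\eps_5,\ \gamma\}.
$$
The roots orthogonal to $\Sigma_1$ are those in $\pm\Sigma_2$. The roots orthogonal to $\Sigma_2$ form the subsystem of type $D_4$ in the span of $\Sigma_1$. The half-sum of $\Sigma_1$ is the root $\eps_1+\eps_3$, and the half-sum of $\Sigma_2$ is $\varpi_7$.

Put $\Sigma=\Sigma_1$ if the given involution has type $D_6+A_1$, and $\Sigma=\Sigma_2$ otherwise. Let $C$ be the conjugacy class of the given involution. The root subgroups $\SL_2$ attached to the elements of $\Sigma$ commute. Let $n$ be the product of the images of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in them. It is conjugate to $\prod_{\beta\in\Sigma}\beta(\sqrt{-1})$, which is the value at $-1$ of the half-sum of $\Sigma$. So $n\in C$.

Let $S$ be the torus generated by the cocharacters in $\Sigma$. Its Lie algebra $\mathfrak a$ is spanned by the elements $h_\beta$, $\beta\in\Sigma$, of a Chevalley basis. The element $n$ inverts $S$, and its $(-1)$-eigenspace in the Cartan subalgebra $\mathfrak t$ is $\mathfrak a$. It acts trivially on the root spaces $\g_\alpha$ with $\alpha\perp\Sigma$. Let $S^\circ\subset S$ be the dense open set where $\alpha(s^2)\ne1$ for all roots $\alpha$ not orthogonal to $\Sigma$. We claim that the map
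$$
G\times S^\circ\to C\times C,\qquad
(g,s)\mapsto(gng^{-1},\ gsns^{-1}g^{-1})
$$
is dominant.

Put $n'=sns^{-1}$, so that $nn'=s^{-2}$. The tangent spaces to $C$ at $n$ and $n'$ are $\g/\g^n$ and $\g/\g^{n'}$. Therefore the differential at $(1,s)$ is surjective provided that
\begin{equation}\label{eqSum}
\g^n+\mathfrak a+\g^{n'}=\g.
\end{equation}
The invariant symmetric form on $\g$ normalized by $(h_\beta,h_\beta)=2$ is nondegenerate, since the Cartan matrix has determinant $2$. If $x$ is orthogonal to the left-hand side of \eqref{eqSum}, then $nx=n'x=-x$. So $x$ is fixed by $s^2$, that is, $x\in\mathfrak t\oplus\bigoplus_{\alpha\perp\Sigma}\g_\alpha$. Now $nx=-x$ gives $x\in\mathfrak a$. The form is nondegenerate on $\mathfrak a$, so $x=0$. This proves the claim.

By \eqref{eqDense}, some point of $C(K)$ gives a pair $(y,y')$ in the image of our map. Then $yy'$ is semisimple, and its connected centralizer $M$ is a reductive group of rank $7$ whose roots are conjugate to those orthogonal to $\Sigma$. Each element of $\Gal(F_s/F)$ sends $yy'$ to itself or to $y'y=(yy')^{-1}$, so $M$ is defined over $F$.

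Choose a maximal $F$-torus of $M$. The Galois group preserves the set of roots of $M$ and the set of roots orthogonal to them. One of these two sets has the form $\{\pm\beta_1,\pm\beta_2,\pm\beta_3\}$. The three pairs $\{\pm\beta_i\}$ define a cubic \'etale algebra $L$, and the equivariant map $\{\pm\beta_i\}\mapsto\beta_i(-1)$ is a point of $Y(L)$.
\end{proof}

The first involution is supplied by the open orbit argument of \cite{Ga01}, which we recall in the form we need.

\begin{lem}\label{lemE6}
If the Tits algebra of $\g$ is split, then $G$ has a cocharacter $\lambda$ over $F_s$, conjugate to $\varpi_7$, such that the pair $\{\pm\lambda\}$ is Galois stable. In particular, $\lambda(-1)\in G(F)$ is an involution of type $E_6$.
\end{lem}
\begin{proof}
The $56$-dimensional module $V$ is defined over $F$. Over $F_s$, let $v_\pm$ be vectors of weights $\pm\varpi_7$, and put $v=v_++v_-$. The other $54$ weights are $\pm(\varpi_7-\alpha)$, where $\alpha$ is a root with $(\alpha,\varpi_7)=1$, and the vectors $e_{\mp\alpha}v$ span the corresponding weight spaces. Also $h_{\alpha_7}v=v_+-v_-$. So the orbit of $[v]$ in $\mathbb P(V)$ is open, and its stabilizer is smooth of dimension $133-55=78$. The stabilizer contains the subsystem subgroup $E_6$, which is therefore its identity component.

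The open orbit has an $F$-point. The identity component $M$ of its stabilizer is an $F$-form of this $E_6$. No root is orthogonal to $E_6$, so the centralizer of a maximal $F$-torus of $M$ is a maximal $F$-torus of $G$. Take for $\pm\lambda$ its two primitive cocharacters orthogonal to the roots of $M$.
\end{proof}

\section{$D_6+A_1$-construction}

To iterate Proposition~\ref{propTrade} we have to move cubic extensions down to the base field.

\begin{lem}\label{lemWeil}
Let $K/F$ be a Galois extension of $2$-power degree $m$, and let $L$ be a cubic \'etale $K$-algebra with $Y(L)\ne\varnothing$. Then $Y(KF')\ne\varnothing$ for some separable extension $F'/F$ of degree dividing $3^m$.
\end{lem}
\begin{proof}
The restriction map $\Hom_F(L,F_s)\to\Hom_F(K,F_s)$ has $3^m$ sections. The Galois group permutes them through a subgroup of $S_3\wr\Gal(K/F)$, so the size of each orbit has no prime divisors other than $2$ and $3$. Some orbit has odd size. This size is then a power of $3$, and it divides $3^m$.

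Let $F'$ be the fixed field of the stabilizer of a section in this orbit. The section gives a homomorphism of $F'$-algebras $L\otimes_FF'\to K\otimes_FF'=KF'$, and hence a point of $Y(KF')$.
\end{proof}

\begin{thm}\label{thmDeg}
Let $\g$ be a Lie algebra of type $E_7$ over $F$ whose Tits algebra has index $n$. Then $\g$ arises from the $D_6+A_1$-construction over a separable extension of $F$ whose degree divides $3$ if $n\le2$, and divides $3^{n-1}$ if $n=4$ or $8$.
\end{thm}
\begin{proof}
If $n=1$, apply Lemma~\ref{lemE6} and then Proposition~\ref{propTrade} with $K=F\times F$. A cubic \'etale algebra has a factor of degree $1$ or $3$, and we conclude by Lemma~\ref{lemY}.

Let $n=2^r>1$. A division algebra of exponent $2$ and degree $n\le8$ is split by a multiquadratic extension of degree $n$. This is due to Albert for $n=4$ (see \cite[\S~16]{KMRT}) and to Rowen for $n=8$ \cite{Ro78}. So there is a tower
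$$
F=K_0\subset K_1\subset\dots\subset K_r
$$
of quadratic extensions, with each $K_i$ Galois over $F$, such that $K_r$ splits the Tits algebra.

We construct separable extensions $F=F_r\subset F_{r-1}\subset\dots\subset F_0$ such that $[F_i:F_{i+1}]$ divides $3^{2^i}$ and $Y(K_iF_i)\ne\varnothing$ for $i<r$. Suppose that $F_{i+1}$ has been found. Then $G(K_{i+1}F_{i+1})$ contains an involution of type $E_6$ (by Lemma~\ref{lemE6}, if $i+1=r$) or of type $D_6+A_1$ (if $i+1<r$). Apply Proposition~\ref{propTrade} to the quadratic extension $K_{i+1}F_{i+1}/K_iF_{i+1}$. It gives a point of $Y$ over a cubic \'etale $K_iF_{i+1}$-algebra. Now Lemma~\ref{lemWeil}, applied to the Galois extension $K_iF_{i+1}/F_{i+1}$ of degree $2^i$, gives $F_i$.

In the end $Y(F_0)\ne\varnothing$, and $[F_0:F]$ divides $3^{1+2+\dots+2^{r-1}}=3^{n-1}$.
\end{proof}

\section{$7A_1$-construction}

Assume now that the Tits algebra is split, so that $\g$ is the twist of the split algebra by a class $\zeta\in\HH^1(F,E_7^{sc})$. Let $H'\subset E_7^{sc}$ be the connected subgroup of type $7A_1$. The algebras coming from $\HH^1(F,H')$ are described by seven quaternion algebras in \cite[\S~4]{Pe}.

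We use two facts about Albert algebras. First, a group of type $E_7$ with a parabolic subgroup of type $P_7$ is attached to an Albert algebra $J$: the derived Levi subgroup is the isometry group of the norm of $J$. Such a group has a parabolic subgroup of type $P_1$ if and only if $J$ is not a division algebra (see the indices $E_{7,1}^{78}$ and $E_{7,3}^{28}$ in \cite{Ti66}). Second, an Albert division algebra remains one over any extension of degree prime to $3$. Indeed, the property is equivalent to the nonvanishing of the Serre--Rost invariant $g_3(J)$, which is killed by $3$ (see \cite[\S~40]{KMRT}, and \cite{PR97} in characteristic $3$).

\begin{thm}\label{thmCrit}
For $\zeta$ and $\g$ as above, the following are equivalent:
\begin{enumerate}
\item[(a)] $\zeta$ lies in the image of $\HH^1(F,H')$;
\item[(b)] $\g$ arises from the $D_6+A_1$-construction;
\item[(c)] $\g$ splits over an extension of degree prime to $3$.
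\end{enumerate}
If the characteristic of $F$ is not $3$, they are also equivalent to
\begin{enumerate}
\item[(d)] the $3$-primary part of the Rost invariant $r(\zeta)$ is zero.
\end{enumerate}
\end{thm}
\begin{proof}
The image of $H'$ in $E_7^{ad}$ lies in $H$, so (a) implies (b). By Lemma~\ref{lemY}, (b) implies (c).

Assume (c). By Lemma~\ref{lemE6}, the group $G$ has a parabolic subgroup of type $P_7$ over a separable extension $K$ of degree at most $2$. Let $J$ be the corresponding Albert $K$-algebra. The group $G_K$ splits over an extension of $K$ of degree prime to $3$, so $J$ is not a division algebra. Hence $G_K$ has a parabolic subgroup of type $P_1$, and Lemma~\ref{lemY} gives (b).

The passage from (b) to (a) is the one in the proof of \cite[Theorem~2]{Pe}, and it needs no extension. The centralizer of a point of $Y(F)$ has a factor of type $D_6$, given by an algebra with orthogonal involution $(A,\sigma)$ of degree $12$ and trivial discriminant. A half-spin module of this factor is a summand of the $56$-dimensional module, so one component of the Clifford algebra is split. By \cite[\S~3]{QT14}, such an $(A,\sigma)$ is an orthogonal sum of three algebras of degree $4$ with orthogonal involutions of trivial discriminant. So $G$ has a subgroup of type $7A_1$ with all seven factors defined over $F$. On a maximal $F$-torus of this subgroup the Galois group acts through the reflections in the seven roots. Hence $\zeta$ is represented by a cocycle in the normalizer of a split maximal torus of $H'$, with image in the Weyl group of $H'$. Such a cocycle takes values in $H'$.

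If $\g$ splits over $E$, then $\zeta_E$ comes from the center, which lies in a split torus, so $\zeta_E$ is trivial. Thus (c) implies (d) by corestriction. Conversely, assume (d). The Rost invariant of $E_7$ is killed by $12$, so $r(\zeta)$ has $2$-power order. It therefore vanishes over the fixed field of a Sylow $3$-subgroup of $\Gal(F_s/F)$, and so over a finite extension of degree prime to $3$. The Rost invariant of the split group $E_7^{sc}$ has trivial kernel \cite{Ga01}, which gives (c).
\end{proof}

\begin{cor*}
Every class in $\HH^1(F,E_7^{sc})$ comes from $H'$ over a separable extension of degree $1$ or $3$. For the class attached to an Albert division algebra, degree $1$ is impossible.
\end{cor*}
\begin{proof}
Combine Theorems~\ref{thmDeg} and~\ref{thmCrit} with the two facts above.
\end{proof}

\section{A division algebra of degree $8$}\label{secDiv}

Choose $x,y\in\GL_4(\CC)$ and $u,v\in\GL_2(\CC)$ with
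$$
x^4=y^4=1,\quad xy=\sqrt{-1}\,yx,\qquad u^2=v^2=1,\quad uv=-vu,
$$
and view all four as elements of $\MM_8(\CC)=\MM_4(\CC)\otimes\MM_2(\CC)$. For $a$ in the group $\Gamma=(\ZZ/4)^2\times(\ZZ/2)^2$ put $e_a=x^{a_1}y^{a_2}u^{a_3}v^{a_4}$. These matrices form a basis of $\MM_8(\CC)$. They satisfy $e_ae_b\in\CC^\times e_{a+b}$ and $e_be_ae_b^{-1}=\langle b,a\rangle e_a$ for a nondegenerate bicharacter $\langle\cdot,\cdot\rangle$, and $e_a$ has trace zero for $a\ne0$. Note that
\begin{equation}\label{eqComm}
\text{$e_a$ and $e_b$ commute if $a\in2\Gamma$ and $2b=0$.}
\end{equation}

The matrices $x^2$, $y^2$, $u$ generate a group $Z\simeq(\ZZ/2)^3$, and $e_a$ commutes with $Z$ only if $e_a\in Z$. The nontrivial elements of $Z$ have trace zero, so $\CC^8$ is its regular representation. Fix an eigenbasis, indexed by the characters of $Z$. The commutant of $Z$ consists of the diagonal matrices in this basis. The group $\Aut(Z)$ permutes the basis, which gives a group $\Omega$ of permutation matrices. It normalizes $Z$ and is transitive on $Z\setminus\{1\}$.

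Consider the reductive group
$$
R=(\GL_8\times\GL_2)/\{(c,c^2)\mid c\in\CC^\times\},
$$
acting on $\MM_8(\CC)$ by conjugation through the first factor. The classes of $(x,u)$, $(y,v)$, $(u,1)$, $(v,1)$ commute in $R$, because the only nontrivial commutators between these pairs are $(\sqrt{-1},-1)$, $(-1,1)$ and their inverses. They define an embedding $\Gamma\to R$ under which $a$ acts by conjugation with $e_a$. We embed $Z$ and $\Omega$ in $R$ by $g\mapsto(g,1)$. Then $Z$ lies in the image of $\Gamma$ and is normalized by $\Omega$.

\begin{prop}\label{propPoly}
Let $V$ be a representation of $R$ and $\chi$ a character of $R$. Let $p\colon V\to\MM_8(\CC)$ be a polynomial map such that $p(gw)=\chi(g)\,g\cdot p(w)$ for all $g\in R$, $w\in V$. If every $p(w)$ has trace zero and scalar square, then $p=0$.
\end{prop}
\begin{proof}
Suppose that $p\ne0$. Choose coordinates $w_1,\dots,w_N$ in which $\Gamma$ acts diagonally, and write $p=\sum c_mw^m$ with $m\in\ZZ^N$ and $c_m\in\MM_8(\CC)$. By equivariance, $c_m\in\CC e_{a(m)}$, where $a(m)=a_0+\varphi(m)$ for some $a_0\in\Gamma$ and some homomorphism $\varphi\colon\ZZ^N\to\Gamma$.

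Let $\Pi$ be the convex hull of $\{m\mid c_m\ne0\}$. For a face $\Phi$ of $\Pi$, let $p_\Phi$ be the sum of the terms with $m\in\Phi$. Take a linear form attaining its maximum $\ell$ on $\Pi$ exactly along $\Phi$. Then $p_\Phi^2$ is the sum of the terms of $p^2$ on which this form equals $2\ell$, so $p_\Phi^2$ is scalar. In particular, if $m$ is a vertex, then $c_m$ has scalar square and trace zero. Thus $a(m)$ has order $2$ at every vertex.

\smallskip
\emph{Step 1: either $a(m)\in2\Gamma$ at all vertices of $\Pi$, or at none.}
Any two vertices are joined by a path of edges. So consider an edge $\Phi$ from $m$ to $m+j\mu$, with $\mu$ primitive and $j>0$, and suppose that $a=a(m)\in2\Gamma$. Put $b=\varphi(\mu)$. We must show that $a+jb\in2\Gamma$, and we may assume that $j$ is odd and $b\ne0$.

Both $a$ and $a+jb$ have order $2$, so $2b=0$. By \eqref{eqComm}, $e_a$ commutes with $e_b$. We can write
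$$
p_\Phi=w^me_a\big(f(w^\mu)+g(w^\mu)e_b\big),
$$
where $f$ is an even polynomial with $f(0)\ne0$ and $g$ is an odd polynomial of degree $j$. The matrices $e_a^2$ and $e_b^2$ are nonzero scalars. So the $e_b$-component of $p_\Phi^2$ is a nonzero multiple of $2w^{2m}f(w^\mu)g(w^\mu)$. This is impossible, as $p_\Phi^2$ is scalar.

\smallskip
\emph{Step 2: both kinds of vertices occur.}
Decompose $V=\bigoplus_\psi V_\psi$ according to the characters of $Z$, and write $p=\sum_dp_d$, where $p_d$ has multidegree $d=(d_\psi)$. Let $W_d\subset\MM_8(\CC)$ be the span of the values of $p_d$, which is also the span of its coefficients. An element $s\in\Omega$ permutes the spaces $V_\psi$, and equivariance gives
$$
W_{sd}=sW_ds^{-1}.
$$

Fix a vertex $d$ of the convex hull of the multidegrees occurring in $p$. Then $sd$ is also a vertex for each $s\in\Omega$. So $p_{sd}=p_\Phi$ for some face $\Phi$ of $\Pi$, and therefore
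\begin{equation}\label{eqVertex}
\text{$W_{sd}$ contains $e_{a(m)}$ for some vertex $m$ of $\Pi$.}
\end{equation}

Since $p_d$ is multihomogeneous, $Z$ acts on $W_d$ by conjugation through a single character $\psi$. It then acts on $W_{sd}$ through $z\mapsto\psi(s^{-1}zs)$. By \eqref{eqComm}, the matrix in \eqref{eqVertex} commutes with $x^2$, so $\psi(s^{-1}x^2s)=1$ for all $s\in\Omega$. Hence $\psi$ is trivial, and $p_d$ is diagonal. Its diagonal entries are polynomials with equal squares, so they agree up to sign. Thus $W_d$ is a line.

By \eqref{eqVertex}, this line is spanned by some $e_a$ with $a\ne0$. As $e_a$ commutes with $Z$, it lies in $Z\setminus\{1\}$. So there are $s,s'\in\Omega$ with $W_{sd}=\CC x^2$ and $W_{s'd}=\CC u$. Now \eqref{eqVertex} gives a vertex with $a(m)\in2\Gamma$ and a vertex with $a(m)\notin2\Gamma$, contrary to Step~1.
\end{proof}

\begin{thm}\label{thmDiv}
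There are a field $k\supset\CC$ and a central division $k$-algebra $B$ of degree $8$ such that $B^{\otimes2}$ has index $2$ and $B$ contains no quadratic extension of $k$.
\end{thm}
\begin{proof}
Take a generically free representation $V$ of $R$ and put $k=\CC(V)^R$. Let $B$ and $Q$ be the twists of $\MM_8$ and $\MM_2$ by the generic $R$-torsor over $k$. The space $\CC^8\otimes\CC^8\otimes(\CC^2)^*$ is a representation of $R$, so $2[B]=[Q]$ in the Brauer group.

The elements of $B$ are the $R$-equivariant rational maps $V\dashrightarrow\MM_8(\CC)$. The least common denominator of such a map is a semi-invariant. Clearing it and applying Proposition~\ref{propPoly}, we see that $B$ has no nonzero element of reduced trace zero whose square lies in $k$. In particular $B$ has no nonzero element of square zero, so it is a division algebra. It has no quadratic subfield $k(\sqrt c)$ either, since $\sqrt c$ would be such an element. Finally, $Q$ is not split. Otherwise $B$ would have exponent $2$, and so a quadratic subfield by \cite{Ro78}.
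\end{proof}

Taking $V=\MM_8(\CC)^m$ in Proposition~\ref{propPoly}, we see that the generic division algebra of degree $8$ over $\CC$ has no quadratic subfield. Equivalently, there is no $2$-central polynomial on complex $8\times8$ matrices. Such polynomials do exist in sizes $2q$ and $4q$ with $q$ odd \cite{KMR}.

\section{$A_7$-construction}

The split group $E_7^{ad}$ contains $\SL_8/\mu_4$. Under this subgroup the Lie algebra decomposes as $\Sl_8\oplus\Lambda^4$, and this is a $\ZZ/2$-grading. The $56$-dimensional module of the simply connected cover decomposes as $\Lambda^2\oplus(\Lambda^2)^*$.

Let $k$ and $B$ be as in Theorem~\ref{thmDiv}. Since $4[B]=0$, the class of $B$ in $\HH^1(k,\PGL_8)$ lifts to $\HH^1(k,\SL_8/\mu_4)$. Twisting by a lift gives a graded Lie algebra $\f=\f_0\oplus\f_1$ of type $E_7$ over $k$, with $\f_0=\Sl_1(B)$. Let $\tau$ be an indeterminate, put $F=k(\tau^2)$, and define
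$$
\g=(\f_0\otimes F)\oplus(\f_1\otimes\tau F)\subset\f\otimes k(\tau).
$$

\begin{thm}\label{thmEx}
The Lie algebra $\g$ over $F$ has Tits algebra of index $2$ and splits over an extension of degree $8$. It does not arise from the $D_6+A_1$-construction.
\end{thm}
\begin{proof}
The grading automorphism of $\f$ generates the center of the twisted group $\SL_1(B)/\mu_4$. So $\g$ also comes from a class in $\HH^1(F,\SL_8/\mu_4)$ lifting $B_F$. Its Tits algebra is Brauer equivalent to the twist of $\End(\Lambda^2)$, that is, to $B_F^{\otimes2}$, which has index $2$. Over a maximal subfield of $B_F$ the subgroup $\SL_1(B_F)/\mu_4$ of rank $7$ splits, and hence so does $\g$.

Let $K/k$ be an extension of degree at most $2$. Then $B_K$ is a division algebra, for otherwise $K$ would be a quadratic subfield of $B$. It follows that
\begin{equation}\label{eqNo}
\text{no nonzero $z\in\f_0\otimes K$ has all eigenvalues of $\ad z$ in $K$.}
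\end{equation}
Indeed, for such a $z$ the roots of the reduced characteristic polynomial have differences in $K$ and sum zero, so they lie in $K$. In a division algebra this forces $z$ to be a scalar, and so $z=0$.

Suppose that $\g$ arises from the $D_6+A_1$-construction. Then it contains a form $\s$ of the subalgebra $\Sl_2$ attached to the root $\gamma$. Let $\kappa$ be the Killing form of the ambient algebra of type $E_7$. For $z\in\s\otimes_Fk(\tau)$ the characteristic polynomial of $\ad z$ is
\begin{equation}\label{eqChar}
T^{67}\,(T^2-\nu(z))^{32}\,(T^2-4\nu(z)),\qquad\nu(z)=\kappa(z,z)/72,
\end{equation}
as one sees on the multiples of $h_\gamma$, whose conjugates are dense.

Let $\mathcal O$ be the local ring of $k[\tau]$ at $\tau=0$. The intersection of $\s\otimes_Fk(\tau)$ with $\f\otimes\mathcal O$ is a direct summand of rank $3$. Setting $\tau=0$ gives a $3$-dimensional subspace $\bar\s\subset\f$. The intersection is stable under the composite of the grading automorphism with $\tau\mapsto-\tau$, since this composite fixes $\g$ pointwise. Hence $\bar\s$ is a graded subspace. Formula \eqref{eqChar} specializes to $\bar\s$. Being a polynomial identity, it holds on $\bar\s$ over every extension of $k$.

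If $\bar\s$ contains a nonzero $z\in\f_0$, then \eqref{eqChar} contradicts \eqref{eqNo} for $K=k(\sqrt{\nu(z)})$. So $\bar\s\subset\f_1$. The quadratic form $\nu$ on $\bar\s$ has a nonzero isotropic vector $e$ over an extension $K$ of degree at most $2$, and $e$ is nilpotent by \eqref{eqChar}. By the Jacobson--Morozov theorem there is an $\Sl_2$-triple $(e,h,f)$ in $\f\otimes K$. The homogeneous components satisfy $h_0=[e,f_1]$ and $[h_0,e]=2e$. By Morozov's lemma, these two relations imply that $h_0$ is the neutral element of an $\Sl_2$-triple (for both results see \cite[VIII, \S~11]{Bou}). So $h_0$ is a nonzero element of $\f_0\otimes K$ and $\ad h_0$ has integer eigenvalues, again contradicting \eqref{eqNo}.
\end{proof}

\begin{cor*}
For this algebra, the symmetric space $Y$ has points over extensions of degrees $3$ and $8$, and hence a zero-cycle of degree $1$, but it has no rational point.
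\end{cor*}
\begin{proof}
Combine Theorems~\ref{thmDeg} and~\ref{thmEx} with Lemma~\ref{lemY}.
\end{proof}

Homogeneous spaces with a zero-cycle of degree $1$ and no rational point were first found by Florence \cite{Fl04} and, in the projective case, by Parimala \cite{Pa05}. Here the stabilizer is connected and semisimple.

\end{document}
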